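\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{\textbf{Dimension-free attainment of the Holevo bound and minimax estimation of many linear functionals of a quantum state}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In classical statistics the sample mean of a random vector has mean squared error equal to the trace of the covariance divided by $n$, for every sample size and in every dimension. For noncommuting quantum observables the corresponding benchmark is the Holevo bound, whose attainability is usually proved for a fixed model as $n\to\infty$. We prove a finite sample version. For any $M$ bounded observables on any separable Hilbert space, a single measurement of $n$ copies attains the Holevo bound at every state, up to a normalized remainder of order $(M/n)^{1/4}$. The remainder does not depend on the dimension, the rank or the spectrum of the state. We then replace $M$ by an effective dimension, which allows infinitely many observables, and prove a matching local minimax lower bound. The Holevo bound is thus the sharp minimax constant when the effective dimension is $o(n)$, and this range cannot be enlarged. As applications we obtain the sharp constant for states of rank $r$ in dimension $d$ when $rd=o(n)$, and for all $k$-local observables of $q$ qubits when $q^k=o(n)$. We also show that the position and momentum densities of a particle can be estimated from the same copies with no first order loss from their incompatibility.
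\end{abstract}

\noindent\textit{Keywords and phrases}: Holevo bound, quantum minimax estimation, functional estimation, collective measurements, low rank states.

\section{Introduction}

Let $A_1,A_2,\ldots$ be observables, and suppose that their expectations $\Tr\,\rho A_j$ are to be estimated from $n$ copies of an unknown state $\rho$. If the observables commute, one measures all of them on each copy and averages. If they do not commute, the sample means cannot be measured jointly. Holevo \cite{Holevo} identified the price of this incompatibility. If $Z$ is the complex covariance matrix of the observables, the natural benchmark for $n$ times the mean squared error is
\[
\Tr\,Z+\Tr\,|\Im Z| .
\]
The first term is the classical variance, and the second is at most equal to the first.

Whether this bound can be attained is a central question of quantum statistics. Positive answers have been obtained through quantum local asymptotic normality (LAN) and related methods; cf.\ \cite{HM,GJK,KG,GG,YFG,YCH,Zhou}. In particular, Lahiry and Nussbaum \cite{LN} proved LAN for states of rank $r$ in dimension $d$ with distinct nonzero eigenvalues. From it they derived the sharp local minimax constants for estimating the state and for estimating one linear functional. In these results the model is fixed while $n\to\infty$. They therefore do not apply when the dimension is comparable to $n$ or larger, when eigenvalues are close, or when the number of functionals grows. All three situations are typical of many-body and nonparametric problems. Sharp nonparametric constants are known for pure states \cite{LN22}, where the equivalence with Gaussian white noise of \cite{BGN} is available.

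A second line of work gives bounds that hold for all $n$, at the cost of the sharp constant. Combining an inequality of Mishra, Lami and Wilde \cite{MLW} with the minimax theorem, Grewal, Pelecanos, Spilecki, Tang and Wright \cite{GPSTW} showed that twice the classical worst case variance can be attained in any dimension. Unbiased estimators of the whole state, with dimension dependent remainders, are given in \cite{PSW}, and finite sample collective inference is also studied in \cite{Ning}. To our knowledge, no earlier result attains the Holevo bound with a remainder that is uniform over all Hilbert spaces and all states.

This paper makes three contributions. First, we prove such a result. If $A_1^2+\cdots+A_M^2\le v\mathbf 1$, then one measurement satisfies
\begin{equation}\label{intro}
n\,E_\rho\sum_{j=1}^M(\hat\Psi_j-\Tr\,\rho A_j)^2\ \le\ \Tr\,Z(\rho)+\Tr\,|\Im Z(\rho)|+Kv\Big(\frac Mn\Big)^{1/4}
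\end{equation}
for every state $\rho$, where $K$ is an absolute constant. No assumption is made on $\rho$, and no localization of $\rho$ is needed. Indeed $n$ may be far too small to learn the state.

Secondly, we extend (\ref{intro}) to infinitely many observables, with $M$ replaced by the effective rank of $Z(\rho)$, and we prove a finite sample lower bound of the same form. This determines the local minimax risk of a Hilbert space valued linear functional whenever the effective rank is $o(n)$. The two minimax theorems of \cite{LN} are special cases.

Finally, we apply these results to low-rank tomography in growing dimension, to local observables of many-body systems, and to nonparametric estimation of two complementary densities.

The proof does not use LAN. The main measurement couples the sample means to Gaussian pointers, an idea that goes back to Arthurs and Kelly \cite{AK}. Related couplings are used in \cite{GJK,Tsang25} to approach the Holevo bound and in \cite{Sinha} for shadow tomography. When $M$ is nearly as large as $n$, the pointers disturb the system by much more than $n^{-1/2}$. Moreover, the disturbance depends on the pointer covariance, which has to be learned from the data. Two ideas deal with this. We add independent noise to each copy so that its total disturbance has a fixed law, which makes the risk a quadratic function of a single linear functional of $\rho$. We then bound every term in the Hermite expansion of this functional by means of one averaged Gram matrix.

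\subsection{Outline of results}
Section 2 defines the Holevo bound and the effective dimension. Section 3 describes the pointer measurement. Section 4 contains the main results: the upper bounds (Theorems \ref{finite} and \ref{general}) and the local minimax theorem (Theorem \ref{minimax}). Section 5 gives the applications and shows that the condition on the effective dimension is necessary. The main theorems are proved in Appendix A and the technical lemmas in Appendix B.

\subsection{Notation}
Hilbert spaces are separable, and inner products are linear in the second entry. The operator, trace and Hilbert-Schmidt norms are $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$. Vectors and tensors carry the Euclidean norm $\|\cdot\|$. The letter $K$ denotes absolute constants, which may change from line to line.

\section{Quantum mechanics preliminaries}

\subsection{States, functionals and risk}
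A state $\rho$ on $\cH$ is a positive operator of trace one. A purification of $\rho$ is a unit vector $\psi\in\cH\otimes\cH'$ whose reduced state is $\rho$. Operators on $\cH$ act on $\psi$ through the first factor. The Bures distance $b(\rho,\sigma)$ is the infimum of $\|\psi-\psi'\|$ over purifications of $\rho$ and $\sigma$ in a common space.

A \emph{family} is a finite or countable sequence $A=(A_j)$ of bounded self-adjoint operators with
\[
v=v(A):=\Big\|\sum_jA_j^2\Big\|<\infty .
\]
Thus $\sum_j\|A_j\xi\|^2\le v\|\xi\|^2$ for all vectors $\xi$. The family defines the functional
\[
\Psi(\rho)=(\Tr\,\rho A_j)_j\in\ell^2,\qquad \|\Psi(\rho)\|^2\le v .
\]
An estimator $\hat\Psi$ based on $n$ copies is a positive operator valued measure (POVM) on $\cH^{\otimes n}$ with outcomes in $\ell^2$. Its risk is $E_\rho\|\hat\Psi-\Psi(\rho)\|^2$. Weighted quadratic losses are covered by absorbing the weights into $A$. For a real orthogonal projection $P$ on $\ell^2$, the family $PA=(\sum_kP_{jk}A_k)_j$ has functional $P\Psi$, and $v(PA)\le v(A)$.

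\subsection{The Holevo bound and the effective dimension}
Define
\[
Z_{jk}(\rho)=\Tr\,\rho A_jA_k-\Psi_j(\rho)\Psi_k(\rho),\qquad \Omega(\rho)=\Im Z(\rho).
\]
Then $Z\ge0$, $\Tr\,Z\le v$, and $\Omega$ is real and antisymmetric. The Holevo bound for a completely unknown state is (cf.\ \cite{Holevo,TAD})
\begin{equation}\label{holevo}
\cC_A(\rho)=\Tr\,Z+\|\Omega\|_1=\max_J\Tr\,(I+iJ)Z ,
\end{equation}
where $J$ runs over the real antisymmetric contractions. Since $0\le I+iJ\le2I$, we have $\|\Omega\|_1\le\Tr\,Z$ and $\cC_A\le2v$. Also $\cC_{PA}\le\cC_A$.

Let $\lambda_1\ge\lambda_2\ge\ldots$ be the eigenvalues of $\Re Z(\rho)$, and put
\[
t_D(\rho)=\frac1v\sum_{l>D}\lambda_l .
\]
We say informally that the effective dimension at $\rho$ is at most $D$ when $t_D(\rho)$ is small.

\begin{lemma}\label{cont}
Let $v\le1$, and let $t_D$ be defined without the factor $1/v$. If $b(\rho,\sigma)\le\delta$, then
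\[
|\cC_A(\rho)-\cC_A(\sigma)|\le8\delta,\qquad |t_D(\rho)^{1/2}-t_D(\sigma)^{1/2}|\le2\delta .
\]
If $P$ projects on the first $D$ eigenvectors of $\Re Z(\sigma)$, then $\cC_{PA}(\sigma)\ge\cC_A(\sigma)-4t_D(\sigma)^{1/2}$.
\end{lemma}

\section{Joint measurement of the sample means}

In this section $A=(A_1,\ldots,A_M)$ satisfies $v\le1$, and $N$ copies are available. Fix $\gamma>0$ and put $\tau=\gamma/N$. A real symmetric $M\times M$ matrix $\Gamma$ is \emph{admissible} if $0<\Gamma\le\gamma I$. For admissible $\Gamma$ the measurement is as follows.

\begin{enumerate}
\item Prepare $M$ pointers in the state $\phi\in L^2(\R^M)$, where $\phi(y)$ is the square root of the density of $\mathcal N(0,\Gamma/N)$.
\item Draw independent classical vectors $z_1,\ldots,z_N\sim\mathcal N(0,(\gamma I-\Gamma)/N)$.
\item Apply to the pointers and the copies the unitary
\[
U=\bigotimes_{k=1}^N\exp\Big(i\sum_{a=1}^M(y_a+z_{k,a})A_a\Big),
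\]
in which $y$ acts by multiplication and the $k$th factor acts on the $k$th copy.
\item Measure the commuting momenta $p_j=-i\,\partial/\partial y_j$, and output $X=p/N$.
\end{enumerate}

The purpose of step 2 is that $w=y+z_k$ has the law $\mathcal N(0,\tau I)$ whatever $\Gamma$ is. For $w\in\R^M$ and an operator $B$ write
\[
W=\sum_aw_aA_a,\qquad B(s)=e^{-isW}Be^{isW},\qquad \tilde A_j(w)=\int_0^1A_j(s)\,ds .
\]
The disturbance is described by the function
\[
G_\rho(w)=\big(\Tr\,\rho(\tilde A_j(w)-A_j)\big)_{j\le M},
\]
regarded as an element of the real Hilbert space $\mathcal L=L^2(\mathcal N(0,\tau I);\R^M)$. It is linear in $\rho$ and does not depend on $\Gamma$. For $u\in\mathcal L$ and independent $y\sim\mathcal N(0,\Gamma/N)$, $z\sim\mathcal N(0,(\gamma I-\Gamma)/N)$, define
\[
\bar u=E\,u(y+z),\qquad (T_\Gamma u)(y)=E[u(y+z)\mid y]-\bar u,\qquad
Q(\Gamma,u)=\tfrac14\Tr\,\Gamma^{-1}+N\,E\|T_\Gamma u\|^2 .
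\]
Since $T_\Gamma$ is a contraction,
\begin{equation}\label{lip}
\big|Q(\Gamma,u)^{1/2}-Q(\Gamma,u')^{1/2}\big|\le\sqrt N\,\|u-u'\|_{\mathcal L}\quad\text{for all admissible }\Gamma .
\end{equation}
Also $Q(\Gamma,u)$ is continuous in $\Gamma$. This is clear for polynomials $u$, and follows in general from (\ref{lip}).

\begin{lemma}\label{variance}
(i) In an orthonormal basis of $\mathcal L$, the map $\rho\mapsto G_\rho$ is the functional of a family $A'$ with $v(A')\le\tau$.

(ii) For every state $\rho$ and every admissible $\Gamma$, we have $E_\rho X=\Psi(\rho)+\bar G_\rho$ and
\[
N\,E_\rho\|X-E_\rho X\|^2\le\big((\Tr\,Z(\rho))^{1/2}+\tau^{1/2}\big)^2+Q(\Gamma,G_\rho).
\]
\end{lemma}

To first order in $w$ we have $G_\rho(w)\approx\Omega^Tw$. This suggests that $Q$ is close to $\frac14\Tr\,\Gamma^{-1}+\Tr\,\Gamma\Omega\Omega^T$, whose infimum is $\|\Omega\|_1$. The next lemma is the key estimate. It controls all higher orders with no dependence on $\cH$.

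\begin{lemma}\label{oracle}
Let $\eta>0$ and $\gamma=M/\eta$, and suppose $\tau\le1/4$. For every state $\rho$ there is an admissible $\Gamma$ with
\[
Q(\Gamma,G_\rho)\le\|\Omega(\rho)\|_1+\eta+9(\tau/\eta)^{1/2}+48\,\tau/\eta .
\]
\end{lemma}

\section{Optimal estimation of linear functionals}

\subsection{Preliminary estimator}
The matrix $\Gamma$ of Lemma \ref{oracle} depends on $\rho$. To choose it from the data we need a rough estimator whose risk does not depend on the dimension.

\begin{lemma}\label{prelim}
For every family $A$ and every $m\ge1$ there is an estimator based on $m$ copies with
\[
E_\rho\|\hat\Psi-\Psi(\rho)\|^2\le\frac{2\,\Tr\,Z(\rho)}m\le\frac{2v}m\qquad\text{for all states }\rho .
\]
\end{lemma}

This lemma is essentially known. The bound for a given prior is due to \cite{MLW}, and the passage to the worst case is in \cite{GPSTW}, following \cite{HW}. We include a proof because we need the state dependent form in infinite dimension.

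\subsection{Attainment of the Holevo bound}
We use a small part of the sample to estimate $G_\rho$. The estimate serves both to select $\Gamma$ and to remove the bias $\bar G_\rho$. The remaining copies are measured as in Section 3.

\begin{theorem}\label{finite}
Let $A=(A_1,\ldots,A_M)$ be a family on any Hilbert space, and let $n\ge1$. There is an estimator based on $n$ copies such that, for every state $\rho$,
\begin{align*}
n\,E_\rho\|\hat\Psi-\Psi(\rho)\|^2&\le\cC_A(\rho)+Kv\,(M/n)^{1/4},\\
n\,\|E_\rho\hat\Psi-\Psi(\rho)\|^2&\le Kv\,(M/n)^{1/4}.
\end{align*}
\end{theorem}

For larger families we first estimate the leading eigenspace of the covariance and apply Theorem \ref{finite} on it.

\begin{theorem}\label{general}
Let $A$ be any family, let $n\ge1$ and $\eta>0$, and put $D=\lfloor\eta^5n\rfloor$. There is an estimator based on $n$ copies such that, for every state $\rho$,
\[
n\,E_\rho\|\hat\Psi-\Psi(\rho)\|^2\le\cC_A(\rho)+Kv\Big(\eta+\frac{t_D(\rho)}\eta\Big).
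\]
\end{theorem}

\subsection{The local minimax risk}
Given a state $\sigma$ and $0<\delta\le1$, let $\Sigma_\delta(\sigma)$ be any set of states with
\[
\{\rho:b(\rho,\sigma)\le\delta,\ \operatorname{rank}\rho\le\operatorname{rank}\sigma\}\subset\Sigma_\delta(\sigma)\subset\{\rho:b(\rho,\sigma)\le\delta\}.
\]
Define
\[
R_n(\sigma,\delta)=\inf_{\hat\Psi}\sup_{\rho\in\Sigma_\delta(\sigma)}E_\rho\|\hat\Psi-\Psi(\rho)\|^2,
\]
where the infimum is over all POVMs on $n$ copies.

\begin{theorem}\label{minimax}
For every family $A$, every state $\sigma$, all integers $n,D\ge1$ and all $0<\delta\le1$,
\[
-K\Big(\delta+\frac D{n\delta^2}+t_D(\sigma)^{1/2}\Big)\le\frac{nR_n(\sigma,\delta)-\cC_A(\sigma)}v\le K\Big(\delta+\Big(\frac Dn\Big)^{1/5}+t_D(\sigma)^{1/2}\Big).
\]
\end{theorem}

The space, the family and the state may all change with $n$. If $D_n=o(n)$ and $t_{D_n}(\sigma)\to0$, then $nR_n=\cC_A(\sigma)+o(v)$ whenever $\delta_n\to0$ and $D_n=o(n\delta_n^2)$. For a fixed family and a fixed state, such a sequence $D_n$ always exists.

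\medskip\noindent\textit{Comparison with other results}
\begin{enumerate}
\item For $M=1$ we have $\Omega=0$, and $\cC_A$ is the variance of the observable. This is the constant in Theorem 6.1 of \cite{LN}.
\item For fixed $M$ and $\cH$, Theorem \ref{finite} gives the asymptotic attainability known from LAN. It does so uniformly over the state space, including the points where the rank changes or eigenvalues coincide.
\item Lemma \ref{prelim} gives the constant $2\,\Tr\,Z$. Theorem \ref{minimax} shows which value in $[\Tr\,Z,\,2\,\Tr\,Z]$ is the true one. For instance, noncommutativity costs nothing to first order if the commutators have small expectations in the sense that $\|\Omega\|_1=o(v)$.
\end{enumerate}

\section{Applications}

\subsection{Low-rank states in growing dimension}
Let $\cH=\mathbb C^d$ with $d\ge2$, and let $A$ be an orthonormal basis of the Hermitian matrices. Then $v=d$, and the loss is $\|\hat\rho-\rho\|_2^2$. Let $\mu_1\ge\cdots\ge\mu_d$ be the eigenvalues of $\rho$. We have $\Tr\,Z=d-\sum_i\mu_i^2$. In an eigenbasis of $\rho$, the matrix $\Omega$ splits into $2\times2$ blocks indexed by $i<j$, with entries $\pm(\mu_i-\mu_j)/2$. Hence
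\[
\cC(\rho)=d-\sum_i\mu_i^2+\sum_{i<j}(\mu_i-\mu_j)=\sum_i\mu_i(1-\mu_i)+\sum_{i<j}2\mu_i\ \ge\ \frac d2 .
\]
If $\rho$ has rank at most $r$, then $\Re Z$ is a real Gram matrix of vectors in $\mathbb C^d\otimes\mathbb C^r$, so $t_{2rd}(\rho)=0$. Theorem \ref{general} with $\eta=(2rd/n)^{1/5}$ and Theorem \ref{minimax} give the following.

\begin{corollary}
There is an estimator such that, for all states $\rho$ of rank at most $r$,
\[
n\,E_\rho\|\hat\rho-\rho\|_2^2\le\Big(1+K\Big(\frac{rd}n\Big)^{1/5}\Big)\Big(\sum_i\mu_i(1-\mu_i)+\sum_{i<j}2\mu_i\Big).
\]
Conversely, every state $\sigma$ of rank at most $r$ satisfies $nR_n(\sigma,\delta)\ge\big(1-K\delta-Krd/(n\delta^2)\big)\,\cC(\sigma)$.
\end{corollary}

This is the constant of Theorem 5.4 of \cite{LN}. It is now valid throughout the range $rd=o(n)$, with no condition on the eigenvalues.

The range cannot be enlarged. For a pure state $\psi$, the covariant measurement of \cite{Hayashi} returns a unit vector $\varphi$ with $E|\la\varphi,\psi\ra|^2=(n+1)/(n+d)$. The estimator $(n|\varphi\ra\la\varphi|+\mathbf 1)/(n+d)$ then has risk
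\[
1-\frac{n^2+2n+d}{(n+d)^2}=\frac{(d-1)(2n+d)}{(n+d)^2}\le\frac{\cC(|\psi\ra\la\psi|)}{n+d},
\]
because $\cC(|\psi\ra\la\psi|)=2(d-1)$. So if $d/n$ stays away from zero, the minimax risk over pure states falls below the Holevo bound by a fixed proportion.

\subsection{Local observables of a many-body system}
Let $A$ consist of the Pauli operators of weight between $1$ and $k$ on $q$ qubits, with $k$ fixed. Then $v=M=O(q^k)$. The $3^j$ Pauli operators with a given support of size $j$ have squared expectations summing to at most $2^j-1\le3^{j-1}$. Hence $\cC_A\ge\Tr\,Z\ge2M/3$ at every state. By Theorem \ref{finite}, the Holevo bound is attained up to the factor $1+K(M/n)^{1/4}$, simultaneously at all states. By Theorem \ref{minimax} it cannot be improved. The sharp constant is thus reached with a number of copies that is polynomial in $q$, although the dimension is $2^q$.

\subsection{Position and momentum densities}
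Let $\cH=L^2(\R)$, with position and momentum operators $\mathsf Q$ and $\mathsf P$. Let $f$ and $f'$ be the densities of $\mathsf Q$ and $\mathsf P$ under $\rho$, restricted to $[0,1]$. Let $(\varphi_j)$ be the trigonometric basis of $L^2[0,1]$, extended by zero. For $\alpha,L>0$ put $a_1=0$ and $a_{2l}=a_{2l+1}=(2l)^\alpha$. Let $\mathcal W$ be the set of states for which both $f$ and $f'$ lie in the Sobolev ellipsoid $\{h:\sum_ja_j^2\la h,\varphi_j\ra^2\le L\}$. Pinsker's weights and constant are
\[
c_j=(1-\kappa^{-\alpha}a_j)_+,\quad \kappa^{2\alpha+1}=\frac{(\alpha+1)(2\alpha+1)Ln}\alpha,\quad
\mathcal P=\big(L(2\alpha+1)\big)^{\frac1{2\alpha+1}}\Big(\frac\alpha{\alpha+1}\Big)^{\frac{2\alpha}{2\alpha+1}} .
\]
The classical minimax risk for one density and $n$ observations is asymptotic to $\mathcal Pn^{-2\alpha/(2\alpha+1)}$ \cite{EP}. Let $r_n(\rho)$ be the sum of the $L^2[0,1]$ risks of the two linear estimators with weights $c_j$, computed as if $n$ observations of $\mathsf Q$ and another $n$ observations of $\mathsf P$ were available.

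\begin{corollary}\label{pinsker}
There are estimators $\hat f,\hat f'$, obtained from one measurement of $n$ copies, such that uniformly over $\rho\in\mathcal W$
\[
E_\rho\big(\|\hat f-f\|^2+\|\hat f'-f'\|^2\big)\le r_n(\rho)+o\big(n^{-\frac{2\alpha}{2\alpha+1}}\big)\le(2+o(1))\,\mathcal P\,n^{-\frac{2\alpha}{2\alpha+1}} .
\]
\end{corollary}

Thus each copy effectively serves as an observation of both position and momentum. Splitting the sample in halves would multiply the last bound by $2^{2\alpha/(2\alpha+1)}$.

\section{Discussion}
We have shown that the Holevo bound is a finite sample quantity, whose validity depends on the effective number of functionals and not on the size of the quantum system. Theorem \ref{finite} also applies to nonlinear parameters of submodels. One takes for $A$ the influence operators at a given or estimated point, and adds the linearization error to the root mean squared risk. Controlling that error requires assumptions on the model, and we have not pursued it.

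The results have limitations. The range $o(n)$ is sharp, but we do not claim that the exponents $1/4$ and $1/5$ are. The remainder is measured in units of $v$, so the bounds are sharp in relative terms only when $\cC_A(\rho)$ is not much smaller than $v$. The main measurement is explicit, whereas the preliminary one comes from the minimax theorem. Finally, our loss is quadratic. For the maximum norm, the best published dimension-free bound exceeds the classical sample size by a factor $\log M$ \cite{JHL,GPSTW}, and our method does not close that gap.

\appendix
\section{Proof of the main theorems}
By scaling we assume $v=1$.

\begin{proof}[Proof of Theorem \ref{finite}]
Put $\eta=(M/n)^{1/4}$. If $\eta>1/4$, Lemma \ref{prelim} gives both claims. Otherwise let
\[
m=\lceil\eta n\rceil\le2\eta n,\qquad N=n-m\ge(1-2\eta)n,\qquad\gamma=M/\eta .
\]
Then $\tau=\gamma/N$ satisfies
\begin{equation}\label{sizes}
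\tau\le2\eta^3\le\tfrac14,\qquad \tau/\eta\le2\eta^2,\qquad \tau N/m\le\eta^2 .
\end{equation}

\textbf{First stage.} By Lemmas \ref{variance}(i) and \ref{prelim}, the first $m$ copies give $\hat G\in\mathcal L$ with
\begin{equation}\label{Ghat}
N\,E_\rho\|\hat G-G_\rho\|_{\mathcal L}^2\le2\tau N/m\le2\eta^2 .
\end{equation}
Fix a dense sequence of admissible matrices. Let $\hat\Gamma$ be its first member with
\[
Q(\hat\Gamma,\hat G)^{1/2}\le\inf_\Gamma Q(\Gamma,\hat G)^{1/2}+\eta .
\]
Let $\Gamma_\rho$ be the matrix of Lemma \ref{oracle}. By (\ref{sizes}), $Q(\Gamma_\rho,G_\rho)\le\|\Omega\|_1+K\eta$. Applying (\ref{lip}) twice,
\[
Q(\hat\Gamma,G_\rho)^{1/2}\le Q(\Gamma_\rho,G_\rho)^{1/2}+\eta+2\sqrt N\,\|\hat G-G_\rho\|_{\mathcal L}.
\]
Since $\|\Omega\|_1\le1$, this and (\ref{Ghat}) give
\begin{equation}\label{EQ}
E_\rho\,Q(\hat\Gamma,G_\rho)\le\|\Omega\|_1+K\eta .
\end{equation}

\textbf{Second stage.} Measure the other $N$ copies as in Section 3 with $\Gamma=\hat\Gamma$, and set $\hat\Psi=X-\bar{\hat G}$. By Lemma \ref{variance}(ii), the conditional mean of $X$ given the first stage is $\Psi(\rho)+\bar G_\rho$. Therefore
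\[
E_\rho\|\hat\Psi-\Psi(\rho)\|^2=E_\rho\|X-\Psi(\rho)-\bar G_\rho\|^2+E_\rho\|\bar{\hat G}-\bar G_\rho\|^2 .
\]
The last term is at most $2\eta^2/N$ by (\ref{Ghat}). It also bounds the squared bias, which proves the second claim. By Lemma \ref{variance}(ii) and (\ref{EQ}), the first term on the right is at most $(\Tr\,Z+\|\Omega\|_1+K\eta)/N$. Since $n/N\le1+4\eta$ and $\cC_A\le2$, the first claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
If $\eta>1/8$, or if $D=0$ so that $t_D=\Tr\,Z$, Lemma \ref{prelim} suffices. Otherwise split the sample into parts of sizes $m$, $m$ and $n'=n-2m$, where $m=\lceil\eta n\rceil$. Then $n'\ge(1-4\eta)n$ and $D+1\le2\eta^5n$.

The matrix $Y=\Re Z+\Psi\Psi^T$ is the functional of the family $\big(\frac12(A_jA_k+A_kA_j)\big)_{j,k}$. This family has $v\le1$, because $\sum_{j,k}\|A_jA_k\xi\|^2\le\|\xi\|^2$. By Lemma \ref{prelim}, the first part gives $\hat Y$ with $E\|\hat Y-Y\|_2^2\le2/m$. From a fixed sequence that is dense among the real projections of rank at most $D+1$, take the first $\hat P$ that maximizes $\Tr\,P\hat Y$ to within $\eta^2$.

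Let $P_*$ project on the span of $\Psi(\rho)$ and the first $D$ eigenvectors of $\Re Z$. Then $\Tr\,(I-P_*)Y\le t_D(\rho)$. Comparing $\hat P$ with $P_*$,
\[
\Tr\,(I-\hat P)Y\le t_D(\rho)+\eta^2+2\sqrt{D+1}\,\|\hat Y-Y\|_2 .
\]
Since $(D+1)/m\le2\eta^4$, the right side has expectation at most $t_D(\rho)+5\eta^2$.

On the second part, estimate $(I-\hat P)\Psi$ by Lemma \ref{prelim}. The risk is at most
\[
\frac2m\,E\,\Tr\,(I-\hat P)Y\le\frac1n\Big(\frac{2t_D(\rho)}\eta+10\eta\Big).
\]
On the third part, estimate $\hat P\Psi$ by Theorem \ref{finite}. In a basis of the range of $\hat P$, the family $\hat PA$ has at most $D+1$ members, and $((D+1)/n')^{1/4}\le\eta$. The risk is thus at most $(\cC_A(\rho)+K\eta)/n'$. We may take the two estimates in the ranges of $I-\hat P$ and $\hat P$ respectively. The risk of their sum is then the sum of the two risks.
\end{proof}

\begin{proof}[Proof of Theorem \ref{minimax}]
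\textbf{Upper Bound.} Apply Theorem \ref{general} with $\eta=\delta+(D/n)^{1/5}+t_D(\sigma)^{1/2}$, so that $\lfloor\eta^5n\rfloor\ge D$. For $\rho\in\Sigma_\delta(\sigma)$, Lemma \ref{cont} gives $t_D(\rho)\le4\eta^2$ and $\cC_A(\rho)\le\cC_A(\sigma)+8\eta$.

\textbf{Lower Bound.} We use the van Trees inequality, as Gill \cite{Gill} did in the asymptotic setting. Here it is applied to purifications, in complex coordinates.

By the last part of Lemma \ref{cont} we may replace $A$ by $PA$. It is then enough to show, for a family of $M\le D$ members with $v\le1$, that
\begin{equation}\label{lower}
nR_n(\sigma,\delta)\ge H-12\delta-\frac{12M}{n\delta^2},\qquad H:=\cC_A(\sigma).
\end{equation}
We assume $H>0$. We may also assume that the estimator takes values in the unit ball.

Let $\psi_0\in\cH\otimes\cH'$ purify $\sigma$, with $\dim\cH'=\operatorname{rank}\sigma$. The vectors $\chi_j=(A_j-\Psi_j(\sigma))\psi_0$ are orthogonal to $\psi_0$ and have Gram matrix $Z(\sigma)$. Let $\mathcal E$ be their complex span, of dimension $M'\le M$. For $z\in\mathcal E$ with $\|z\|\le\delta$ put
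\[
\nu_z=(1+\|z\|^2)^{1/2},\qquad\psi_z=(\psi_0+z)/\nu_z .
\]
Then $\|\psi_z-\psi_0\|\le\delta$, so the reduced state $\rho_z$ lies in $\Sigma_\delta(\sigma)$. Write $\Psi(z)=\Psi(\rho_z)$ and $\chi_j(z)=(A_j-\Psi_j(z))\psi_z$.

The vectors $\psi_z^{\otimes n}$ lie in a finite dimensional space. The compression of the POVM to this space has a positive matrix valued density $F(x)$ with respect to its trace. So the outcome $x$ has density $p_z(x)=\la\psi_z^{\otimes n},F(x)\psi_z^{\otimes n}\ra$. For $\zeta\in\mathcal E$ let $\partial_\zeta=\frac12(\nabla_\zeta-i\nabla_{i\zeta})$ be the holomorphic derivative, and let $\zeta'=(\zeta-\la\psi_z,\zeta\ra\psi_z)/\nu_z$. Then
\[
\partial_\zeta p_z(x)=\la\psi_z^{\otimes n},F(x)\Xi\ra,\qquad\Xi=\sum_{k=1}^n\psi_z^{\otimes(k-1)}\otimes\zeta'\otimes\psi_z^{\otimes(n-k)},
\]
and $\|\Xi\|^2=n\|\zeta'\|^2\le n\|\zeta\|^2$. By the Cauchy-Schwarz inequality for the form $F(x)$, and by direct differentiation,
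\begin{equation}\label{fisher}
E_z|\partial_\zeta\log p_z|^2\le n\|\zeta\|^2,\qquad E_z\,\partial_\zeta\log p_z=0,\qquad\partial_\zeta\Psi_j(z)=\la\chi_j(z),\zeta\ra/\nu_z .
\end{equation}

Take the prior density $\pi(z)\propto(\delta^2-\|z\|^2)_+^2$ on $\mathcal E$. Under it $\|z\|^2/\delta^2$ has the $\mathrm{Beta}(M',3)$ law, which gives $E\|\nabla\log\pi\|^2=8M'(M'+2)/\delta^2$. By rotation invariance,
\begin{equation}\label{prior}
E|\partial_\zeta\log\pi|^2=\frac{2(M'+2)}{\delta^2}\|\zeta\|^2\le\frac{6M}{\delta^2}\|\zeta\|^2 .
\end{equation}

Let $J$ attain the maximum in (\ref{holevo}) at $\sigma$, and write $I+iJ=V^*V$, so that $\|V\|\le\sqrt2$. Put
\[
e=V(x-\Psi(z)),\qquad\zeta_l=\sum_k\overline{V_{lk}}\,\chi_k .
\]
Since $x-\Psi(z)$ is real and $J$ is antisymmetric, $\|e\|^2=\|x-\Psi(z)\|^2$. Also $\sum_l\|\zeta_l\|^2=\Tr\,V^*VZ(\sigma)=H$. Integrating by parts and using (\ref{fisher}),
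\begin{equation}\label{parts}
E\sum_le_l\,\partial_{\zeta_l}\log(\pi p_z)=E\sum_l\Big\la\sum_j\overline{V_{lj}}\,\frac{\chi_j(z)}{\nu_z},\ \zeta_l\Big\ra .
\end{equation}
By (\ref{chi}) below, $\sum_j\|\chi_j(z)/\nu_z-\chi_j\|^2\le(2\delta+\delta^2/2)^2$. So the right side of (\ref{parts}) differs from $H$ by at most $4\delta\sqrt H$. By (\ref{fisher}) and (\ref{prior}), the left side has modulus at most
\[
(E\|e\|^2)^{1/2}\big(H(n+6M/\delta^2)\big)^{1/2}.
\]
Hence the Bayes risk is at least $(\sqrt H-4\delta)_+^2/(n+6M/\delta^2)$. Since $H\le2$, this implies (\ref{lower}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{pinsker}]
Apply Theorem \ref{finite} to the family consisting of $c_j\varphi_j(\mathsf Q)$ and $c_j\varphi_j(\mathsf P)$, for those $j$ with $c_j>0$. Use the estimates as the Fourier coefficients of $\hat f$ and $\hat f'$. The family has $M=O(\kappa)$ members, and $v\le2\sum_jc_j^2\le M$. Note that $\kappa\to\infty$, $\kappa/n\to0$, and $\kappa/n$ is of order $n^{-2\alpha/(2\alpha+1)}$.

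The operators $\sqrt{2\pi}\,\varphi_j(\mathsf Q)\varphi_k(\mathsf P)$ are orthonormal for the Hilbert-Schmidt inner product, as one sees from their integral kernels. By Bessel's inequality,
\[
\sum_{j,k}|\Tr\,\rho\,\varphi_j(\mathsf Q)\varphi_k(\mathsf P)|^2\le\frac{\Tr\,\rho^2}{2\pi}\le1 .
\]
Entries of $\Omega$ within either half of the family vanish. Therefore $\|\Omega\|_2^2\le2$ and $\|\Omega\|_1\le\sqrt{2M}=o(\kappa)$. Theorem \ref{finite} now gives, uniformly in $\rho$,
\[
E_\rho\|\hat\Psi-\Psi\|^2\le\Tr\,Z/n+o(\kappa/n),\qquad\|E_\rho\hat\Psi-\Psi\|^2=o(\kappa/n).
\]
Let $\beta$ be the difference between $\Psi(\rho)$ and the full sequence of Fourier coefficients of $(f,f')$. On $\mathcal W$ we have $\|\beta\|^2\le2L\kappa^{-2\alpha}=O(\kappa/n)$. The cross term $\la E_\rho\hat\Psi-\Psi,\beta\ra$ is thus $o(\kappa/n)$, and the risk is at most $\|\beta\|^2+\Tr\,Z/n+o(\kappa/n)$. Finally,
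\[
\|\beta\|^2+\frac{\Tr\,Z}n=r_n(\rho)\le2\Big(L\kappa^{-2\alpha}+\frac1n\sum_jc_j^2\Big),\qquad\sum_jc_j^2\sim\frac{2\alpha^2\kappa}{(\alpha+1)(2\alpha+1)} .
\]
Substituting the value of $\kappa$ gives the constant $2\mathcal P$.
\end{proof}

\section{Proof of technical lemmas}

\begin{proof}[Proof of Lemma \ref{cont}]
For a unit vector $\psi$, let $\chi$ be the operator on $\ell^2$ with columns $\chi_j=(\mathbf 1-|\psi\ra\la\psi|)A_j\psi$. Then $Z=\chi^*\chi$ and $\|\chi\|_2\le1$. Let $\chi'$ correspond to $\psi'$. Since $\||\psi\ra\la\psi|-|\psi'\ra\la\psi'|\|\le\|\psi-\psi'\|$,
\begin{equation}\label{chi}
\|\chi-\chi'\|_2\le2\|\psi-\psi'\| .
\end{equation}
So $\|Z-Z'\|_1\le4\|\psi-\psi'\|$, and the first claim follows from (\ref{holevo}). The second follows from (\ref{chi}) and the formula $t_D^{1/2}=\min_P\|\chi(I-P)\|_2$, where $P$ runs over the real projections of rank at most $D$. For the minimizing $P$ we have $\|Z-PZP\|_1\le2t_D^{1/2}$, which gives the third claim.
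\end{proof}

\begin{proof}[Proof of Lemma \ref{variance}]
(i) Let $w\sim\mathcal N(0,\tau I)$. For any fixed vector $\xi$,
\[
E\|(e^{\pm isW}-\mathbf 1)\xi\|^2\le s^2E\|W\xi\|^2\le s^2\tau\|\xi\|^2 .
\]
We apply this to both terms of
\[
(A_j(s)-A_j)\xi=e^{-isW}A_j(e^{isW}-\mathbf 1)\xi+(e^{-isW}-\mathbf 1)A_j\xi ,
\]
and then integrate over $s$. The result is
\begin{equation}\label{kick}
E\sum_j\|(A_j(s)-A_j)\xi\|^2\le4s^2\tau\|\xi\|^2,\qquad E\sum_j\|(\tilde A_j(w)-A_j)\xi\|^2\le\tau\|\xi\|^2 .
\end{equation}
Let $(h_l)$ be a real orthonormal basis of $L^2(\mathcal N(0,\tau I))$. The coordinates of $G_\rho$ are the expectations of the operators $A'_{j,l}=E[h_l(w)(\tilde A_j(w)-A_j)]$. By Parseval's identity and (\ref{kick}), $v(A')\le\tau$.

(ii) Let $\psi$ purify $\rho$, and put $\theta=\Psi(\rho)+\bar G_\rho$ and $w_k=y+z_k$. Duhamel's formula gives $-i\,\partial e^{iW}/\partial w_j=e^{iW}\tilde A_j(w)$. Hence
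\[
\Big(\frac{p_j}N-\theta_j\Big)U(\phi\otimes\psi^{\otimes N})
=U\Big[-\frac iN(\partial_j\phi)\,\psi^{\otimes N}+\frac\phi N\sum_{k=1}^N\big(\tilde A_j(w_k)-\theta_j\big)^{(k)}\psi^{\otimes N}\Big],
\]
where the superscript indicates the copy acted on. Take the inner product with $U(\phi\otimes\psi^{\otimes N})$ and average over the $z_k$. This gives $E_\rho X_j=\theta_j$.

Since $\phi$ is real and the operators are self-adjoint, the inner product of the two terms in the bracket is purely imaginary. Their squared norms therefore add. For the first term, $\int(\partial_j\phi)^2=N(\Gamma^{-1})_{jj}/4$. For the second, we separate the diagonal terms in $k$ from the others, and use that the $w_k$ are independent given $y$. Summing over $j$,
\[
N\,E_\rho\|X-\theta\|^2=\tfrac14\Tr\,\Gamma^{-1}+E\sum_j\|(\tilde A_j(w)-\theta_j)\psi\|^2+(N-1)\,E\|T_\Gamma G_\rho\|^2 .
\]
As $\theta_j=E\la\psi,\tilde A_j(w)\psi\ra$, the middle term can only increase when $\theta_j$ is replaced by $\Psi_j(\rho)$. By (\ref{kick}) it is then at most $((\Tr\,Z)^{1/2}+\tau^{1/2})^2$.
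\end{proof}

\begin{proof}[Proof of Lemma \ref{oracle}]
Let $\psi\in\cH\otimes\cH'$ purify $\rho$. Let $\mathcal K$ be the Hilbert space of square integrable $\cH\otimes\cH'$ valued functions of $(u,w)$, where $u$ is uniform on $[0,1]$ and $w\sim\mathcal N(0,\tau I)$. We use the following form of Bessel's inequality. If vectors $\beta_a\in\mathcal K$ satisfy $(\Re\la\beta_a,\beta_{a'}\ra)_{a,a'}\le cI$, then
\begin{equation}\label{bessel}
\sum_a(\Im\la\beta_a,\xi\ra)^2\le c\|\xi\|^2\qquad\text{for all }\xi\in\mathcal K .
\end{equation}
Indeed $\Im\la\beta_a,\xi\ra=\Re\la\beta_a,-i\xi\ra$, and $\Re\la\cdot,\cdot\ra$ is a real inner product.

\textbf{Choice of $\Gamma$.} Let $S$ and $S'$ be the real Gram matrices in $\mathcal K$ of the vectors $A_a(u)\psi$ and $(A_a(u)-A_a)\psi$ respectively. They do not depend on $\Gamma$. We have $\Tr\,S\le1$, and $\Tr\,S'\le4\tau$ by (\ref{kick}). With $|\Omega|=(\Omega\Omega^T)^{1/2}$, define
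\[
\Gamma^{-1}=2|\Omega|+\eta\Big(S+\frac{S'}{4\tau}+\frac IM\Big).
\]
Then $\Gamma\le(M/\eta)I$, so $\Gamma$ is admissible. Since $|\Omega|^{1/2}\Gamma|\Omega|^{1/2}\le I/2$,
\begin{equation}\label{first}
\tfrac14\Tr\,\Gamma^{-1}\le\tfrac12\|\Omega\|_1+\eta,\qquad\|\Gamma^{1/2}\Omega\|_2^2\le\tfrac12\|\Omega\|_1 .
\end{equation}
Put $B_a=\sum_{a'}(\Gamma^{1/2})_{aa'}A_{a'}$, so that $\sum_aB_a^2\le\gamma\mathbf 1$. The vectors
\[
\beta_a=B_a(u)\psi,\qquad\beta'_a=(B_a(u)-B_a)\psi
\]
have real Gram matrices $\Gamma^{1/2}S\Gamma^{1/2}$ and $\Gamma^{1/2}S'\Gamma^{1/2}$. So they satisfy (\ref{bessel}) with $c=1/\eta$ and $c=4\tau/\eta$ respectively.

\textbf{Hermite expansion.} If $h$ is a smooth function with bounded derivatives of a standard normal vector, then
\[
\mathrm{Var}\,h=\sum_{k\ge1}\frac{\|E\nabla^kh\|^2}{k!}
\]
(cf.\ \cite{NP}, Chapter 2). We apply this to each coordinate of $T_\Gamma G_\rho$, as a function of $\sqrt N\,\Gamma^{-1/2}y$. Differentiation in the $a$th variable perturbs $W$ in the direction $B_a/\sqrt N$. For a bounded self-adjoint $B$, the Dyson series is
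\[
e^{-is(W+B)}A_je^{is(W+B)}=\sum_{k\ge0}(-i)^k\int_{0<u_1<\cdots<u_k<s}[B(u_1),[B(u_2),\ldots,[B(u_k),A_j(s)]\ldots]]\,du .
\]
It shows that all derivatives are bounded. It also shows that the expected $k$th derivative is $N^{-k/2}$ times the sum, over the $k!$ permutations of $a_1,\ldots,a_k$, of the tensor
\[
R^{(k)}_{a_1\ldots a_k,j}=(-i)^kE\int_{0<u_1<\cdots<u_k<s<1}\big\la\psi,[B_{a_1}(u_1),[\ldots,[B_{a_k}(u_k),A_j(s)]\ldots]]\psi\big\ra\,du\,ds .
\]
Consequently
\begin{equation}\label{series}
N\,E\|T_\Gamma G_\rho\|^2\le\sum_{k\ge1}k!\,N^{1-k}\|R^{(k)}\|^2 .
\end{equation}

\textbf{Higher order terms.} Write $u=u_1$ and $\iota=(a_2,\ldots,a_k,j)$. Define the self-adjoint operators
\[
C_\iota(u,w)=(-i)^{k-1}\int_{u<u_2<\cdots<u_k<s<1}[B_{a_2}(u_2),[\ldots,[B_{a_k}(u_k),A_j(s)]\ldots]]\,du_2\cdots du_k\,ds .
\]
In the outermost commutator of $R^{(k)}$, the operator $B_{a_1}(u)$ acts directly on $\psi$. Thus
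\[
R^{(k)}_{a_1,\iota}=2\Im\la\beta_{a_1},C_\iota\psi\ra_{\mathcal K}.
\]
For any two families $B'$ and $C'$, the family $(-i[B'_a,C'_\iota])_{a,\iota}$ has $v\le4v(B')v(C')$. This follows by bounding the two products in the commutator separately. Conjugation by a unitary does not change $v$, and the domain of integration of $C_\iota$ has volume at most $1/k!$. Hence
\[
\sum_\iota\|C_\iota\psi\|_{\mathcal K}^2\le\frac{(4\gamma)^{k-1}}{(k!)^2},\qquad\text{and by (\ref{bessel})}\qquad\|R^{(k)}\|^2\le\frac4\eta\,\frac{(4\gamma)^{k-1}}{(k!)^2}.
\]
Since $4\tau\le1$, the terms with $k\ge2$ in (\ref{series}) sum to at most
\begin{equation}\label{higher}
\frac4\eta\sum_{k\ge2}\frac{(4\tau)^{k-1}}{k!}\le\frac{12\tau}\eta .
\end{equation}

\textbf{First order term.} For $k=1$ we have $C_j\psi=\xi_j+\xi'_j$, where
\[
\xi_j=(1-u)A_j\psi,\qquad\xi'_j=\int_u^1(A_j(s)-A_j)\psi\,ds .
\]
Here $\sum_j\|\xi_j\|_{\mathcal K}^2\le1$, and $\sum_j\|\xi'_j\|_{\mathcal K}^2\le\tau$ by (\ref{kick}). Moreover $2\Im\la B_a\psi,\xi_j\ra_{\mathcal K}=(\Gamma^{1/2}\Omega)_{aj}$. Therefore
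\[
R^{(1)}_{a,j}=(\Gamma^{1/2}\Omega)_{aj}+2\Im\la\beta_a,\xi'_j\ra+2\Im\la\beta'_a,\xi_j\ra .
\]
By (\ref{bessel}), the last two arrays have norms at most $2(\tau/\eta)^{1/2}$ and $4(\tau/\eta)^{1/2}$. Using (\ref{first}) and $\|\Omega\|_1\le1$, we obtain
\[
\|R^{(1)}\|^2\le\tfrac12\|\Omega\|_1+9(\tau/\eta)^{1/2}+36\,\tau/\eta .
\]
Together with (\ref{first}), (\ref{series}) and (\ref{higher}), this proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{prelim}]
First let $\pi$ be a prior on finitely many states $\rho_i$. Let $T$ be the Hilbert-Schmidt operator from $\bigoplus_i\cH^{\otimes m}$ to $\cH^{\otimes m}$ with blocks $(\pi_i\rho_i^{\otimes m})^{1/2}$. Let $T=V|T|$ be its polar decomposition, and let $\Pi_i$ project on the $i$th summand. The operators $V\Pi_lV^*$, completed arbitrarily on the orthogonal complement of the range of $T$, form the square root measurement. On outcome $l$ we report $\Psi(\rho_l)$. The joint probability of the state $i$ and the outcome $l$ is $\|\Pi_l|T|\Pi_i\|_2^2$.

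Fix $j$, and put $\Lambda=\sum_i\Psi_j(\rho_i)\Pi_i$ and $B=m^{-1}\sum_kA_j^{(k)}$. The Bayes risk in coordinate $j$ equals $\|[\Lambda,|T|]\|_2^2$. By the Cauchy-Schwarz inequality,
\[
2|\Tr\,\Lambda T^*BT|\le\Tr\,\Lambda|T|\Lambda|T|+\Tr\,B|T^*|B|T^*|\le\Tr\,\Lambda|T|\Lambda|T|+\Tr\,B^2TT^* .
\]
It follows that
\[
\tfrac12\|[\Lambda,|T|]\|_2^2=\Tr\,\Lambda^2|T|^2-\Tr\,\Lambda|T|\Lambda|T|\le\|T\Lambda-BT\|_2^2=\frac1m\sum_i\pi_iZ_{jj}(\rho_i).
\]
Summing over $j$, the Bayes risk is at most the prior mean of $2\,\Tr\,Z/m$.

Now let $\mathcal B$ be the ball of radius $\sqrt v$ in $\ell^2$. In the weak topology it is compact and metrizable, with the usual Borel sets. POVMs with outcomes in $\mathcal B$ correspond to positive unital maps from $C(\mathcal B)$ to the bounded operators on $\cH^{\otimes m}$. These form a compact convex set for pointwise weak$^*$ convergence. The loss is an increasing limit of continuous functions on $\mathcal B$. So the risk is affine and lower semicontinuous in the POVM.

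Apply the minimax theorem \cite{Sion} to the risk minus $2\,\Tr\,Z(\rho)/m$, averaged over a finitely supported prior. It yields one POVM for which this difference is nonpositive at every state.
\end{proof}

\end{document}
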